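\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\ud{\,\textnormal{d}}
\newcommand\ii{\textnormal{i}}
\newcommand\ee{\textnormal{e}}
\newcommand\pt{\partial_t}
\newcommand\cC{\mathcal{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\bn{\mathbf{n}}
\newcommand\fm{\mathfrak{m}}

\title[Inelasticity of soliton collisions for NLS]
{Inelasticity of soliton collisions for subcritical Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing Schr\"odinger equation with a mass subcritical power, we prove that the collision in a multi-soliton with distinct frequencies is always inelastic, the integrable cubic equation on the line being the only exception. The dimension and the number, sizes and speeds of the solitons are arbitrary. The mass radiated faster than $V$ is bounded below by a negative power of $V$. The same holds on the line when the cubic term is perturbed by a defocusing power which is not an odd integer.
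\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the collision of solitary waves for the equation
\begin{equation}\label{NLS}
\ii\pt u+\Delta u+|u|^{p-1}u=0,\quad (t,x)\in\R\times\R^d,\quad 1<p<1+\frac4d .
\end{equation}
By conservation of mass and energy, every $H^1$ solution is global and bounded in $H^1$ (see~\cite{Ca}). Translations, rotations, Galilean transforms and the time reversal $u\mapsto\bar u(-t)$ preserve the equation.

Let $\phi$ be the positive radial $H^1$ solution of $\Delta\phi-\phi+\phi^p=0$ and let $\phi_\omega(x)=\omega^{\frac1{p-1}}\phi(\sqrt\omega x)$. Given frequencies $\omega_k>0$, velocities $v_k\in\R^d$, positions $b_k\in\R^d$ and phases $\gamma_k\in\R$, for $1\le k\le K$, we consider the solitary waves
\begin{equation}\label{def:R}
R_k(t,x)=\ee^{\ii(\frac12v_k\cdot x+(\omega_k-\frac14|v_k|^2)t+\gamma_k)}\phi_{\omega_k}(x-b_k-v_kt)
\end{equation}
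and their sum $R=\sum_kR_k$. Extending a result of Merle~\cite{Me} for the critical power, Martel and Merle constructed multi-solitons.

\begin{proposition}[{\cite[Theorem~1]{MM06}}]\label{PR:1}
If the velocities $v_k$ are distinct, there exist a solution $u$ of~\eqref{NLS} and $C,c_0>0$ such that
\begin{equation}\label{eq:conv}
\|u(t)-R(t)\|_{H^1}\le C\ee^{-c_0t}\quad\text{for all } t\ge0 .
\end{equation}
\end{proposition}

When this solution is followed backwards in time, the waves collide. For $(d,p)=(1,3)$, the formulas of Zakharov and Shabat~\cite{ZS} show that the same waves, and nothing else, are found as $t\to-\infty$: the collision is elastic. It has long been expected that this is special to the integrable equation. We prove it for all waves with distinct frequencies.

\begin{theorem}\label{TH:1}
Let $d\ge1$, $1<p<1+\frac4d$ and $(d,p)\ne(1,3)$. Let $K\ge2$, and assume that the velocities $v_k$ are distinct and that the frequencies $\omega_k$ are distinct. For any solution $u$ of~\eqref{NLS} satisfying~\eqref{eq:conv}, there exist $c,m>0$ such that
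\begin{equation}\label{eq:main}
\liminf_{t\to-\infty}\int_{|x|>V|t|}|u(t,x)|^2\ud x\ \ge\ cV^{-m}\quad\text{for all } V\ge1 .
\end{equation}
In particular, there is no sequence $t_n\to-\infty$ along which $u$ is asymptotic in $L^2$ to a finite sum of solitary waves.
\end{theorem}

On the line, the loss of integrable behavior has been studied near one solitary wave. The cubic equation has two-soliton bound states arbitrarily close to its soliton. Martel~\cite{Ma22} showed that this obstruction to asymptotic stability disappears for the equation
\begin{equation}\label{NLS2}
\ii\pt u+\partial_x^2u+|u|^2u-|u|^{q-1}u=0,\quad (t,x)\in\R\times\R,
\end{equation}
with $q=5$ and frequencies $\omega\le\frac18$. See~\cite{CM,Ma24,Ri} for later results on other perturbations of the cubic equation. Our second theorem is a large data statement for the family~\eqref{NLS2}. For $q>3$, this equation has stable positive solitary waves $\phi_\omega$ for $\omega$ in an interval $(0,\omega_q)$, see~\cite{Oh} and \S\ref{S:4}. The construction of~\cite{MM06} applies to them.

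\begin{theorem}\label{TH:2}
Let $q>3$ be different from an odd integer. Let $K\ge2$, and define $R$ by~\eqref{def:R} from solitary waves of~\eqref{NLS2} with distinct velocities and distinct frequencies. Then any solution of~\eqref{NLS2} satisfying~\eqref{eq:conv} satisfies~\eqref{eq:main} for some $c,m>0$.
\end{theorem}

\begin{remark}
By time reversal, solitary waves which come from $t=-\infty$ without radiation always emit radiation when they collide. Nothing is assumed on the outcome of the collision. The estimate~\eqref{eq:main} also prevents any resolution into breathers or other localized objects moving with bounded speeds. The decay in $V$ is really algebraic, since the left side of~\eqref{eq:main} is at most $CV^{-2}$ by Lemma~\ref{LE:7}.
\end{remark}

\begin{remark}
The method has three limitations. First, it says nothing about two waves with the same frequency. Second, it uses the limited smoothness of the nonlinearity at $u=0$. This excludes only the integrable case in Theorem~\ref{TH:1}, but it excludes from Theorem~\ref{TH:2} the exponent $q=5$ of~\cite{Ma22}. Third, we assume at $+\infty$ the exponential rate given by Proposition~\ref{PR:1}. See~\cite{CF1} for uniqueness results under weaker rates.
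\end{remark}

For Schr\"odinger equations, collisions have been described in perturbative regimes. Fast waves are treated in~\cite{AFS}, and two slow identical waves in~\cite{Mo}; these works bound the defect from above. Perelman~\cite{Pe} showed that a small wave hitting a large one splits into two parts, which she followed on a long but finite time interval. We know of no published proof that a multi-soliton of~\eqref{NLS} radiates a positive mass, in any regime.

For other models, Martel and Merle proved inelasticity for the quartic Korteweg--de Vries equation, when the two speeds are very different or very close~\cite{MM11a,MM11b} and then in an explicit range of speeds~\cite{MM15}. Mu\~noz~\cite{Mu} treated general nonlinearities for small solitons. The energy critical wave equation in dimension five is treated in~\cite{MM18}. We refer to~\cite{Ma18} for a survey.

\smallskip

From~\cite{MM15,MM18} we borrow the general plan: find a tail of the multi-soliton at a large time, then carry this information through the collision. Both steps are different here. The tail is created at the \emph{zeros} of $R$, where the nonlinearity is singular. It is algebraic, although solitary waves decay exponentially (upper bounds on such tails are proved in~\cite{CF2}). To cross the collision, there is no monotonicity formula of Korteweg--de Vries type. We use a localized virial identity, as in~\cite{KMM,Ma22}, and we handle its focusing term by a sup-convolution in the spirit of~\cite{LL}. More details are given in \S\ref{S:3.1}.

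\subsection*{Notation}
We write $x=(x_1,x')$, $\langle f,g\rangle=\Re\int f\bar g\ud x$ and $\|f\|=\|f\|_{L^2(\R^d)}$. Let $F(z)=|z|^{p-1}z$, let $DF$ be its real differential, and let $p_*=\min(1,p-1)$. For bounded $z$ and any $z'$,
\begin{equation}\label{eq:DF}
|DF(z+z')-DF(z)|\lesssim|z'|^{p_*}+|z'|^{p-1}.
\end{equation}
We fix a smooth even function $\chi$ with $\mathbf 1_{[-\frac12,\frac12]}\le\chi\le\mathbf 1_{[-1,1]}$, and we set $P_{\le M}=\chi(|\nabla|/M)$ and $P_{>M}=1-P_{\le M}$. Constants may depend on the parameters of $R$ and on $u$. Under the assumptions of Theorem~\ref{TH:1}, $p$ is not an odd integer.

\section{Preliminaries}\label{S:2}

\subsection{Solitary waves}
View $\phi$ as a function of $r=|x|$ and set $\lambda=-\phi'/\phi$. As $r\to\infty$, one has $\phi\sim cr^{-\frac{d-1}2}\ee^{-r}$ and $\lambda\to1$ (see~\cite{GNN}). Since $\lambda'=\lambda^2-1-\frac{d-1}r\lambda+\phi^{p-1}$, all the derivatives of $\lambda$ tend to $0$. Set
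\[
\kappa_k=\sqrt{\omega_k},\quad X_k(t)=b_k+v_kt,\quad h_k(y)=\kappa_k|y-v_k| .
\]
The function $R_k$ is smooth and does not vanish. For $t\ge1$ and any space-time derivative $\partial^\alpha$,
\begin{equation}\label{eq:Rk}
|\partial^\alpha R_k|\lesssim|R_k|\lesssim\ee^{-th_k(x/t)},\qquad
|R_k|\gtrsim t^{-\frac{d-1}2}\ee^{-th_k(x/t)}\ \text{ for bounded } x/t .
\end{equation}
We define
\[
\cV_k=DF(R_k),\quad \cV=\sum_k\cV_k,\quad \cL=\ii\pt+\Delta+\cV .
\]
Thus $\cV z=V_1z+V_2\bar z$, where $V_1$ is real and $V_1,V_2$ are bounded with all their derivatives. The operator $\cL$ is symmetric for $\int\langle\cdot,\cdot\rangle\ud t$.

\subsection{Linear estimates}
We use three classical facts.

For an interval $I$ of length at most $1$, let
\[
\cS(I)=L^\infty(I;L^2)\cap L^{p+1}(I\times\R^d),\quad
\cN(I)=L^1(I;L^2)+L^{\frac{p+1}p}(I\times\R^d).
\]
Suppose that $(\ii\pt+\Delta+\mathcal U)z=h$, where the real-linear potential $\mathcal U$ is bounded in $L^\infty_{t,x}$ or in $L^\infty_tL_x^{(p+1)/(p-1)}$. Since $p+1<2+\frac4d$, the Strichartz estimates~\cite{Ca}, applied on short subintervals, give
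\begin{equation}\label{eq:Str}
\|z\|_{\cS(I)}\lesssim\min_{t\in I}\|z(t)\|+\|h\|_{\cN(I)} .
\end{equation}

The local smoothing estimate~\cite{CS,KPV} and a Galilean transform give, for $M$ large,
\begin{equation}\label{eq:Kato}
\big\|(1+|x-X_k(t)|)^{-1}P_{>M}\ee^{\ii t\Delta}z_0\big\|_{L^2(\R\times\R^d)}\lesssim M^{-\frac12}\|z_0\| .
\end{equation}

Last, the linearized flow around one solitary wave grows at most linearly in $H^1$ (see~\cite{We85}, and~\cite{Kw} for the nondegeneracy of $\phi$). Indeed, it is affine in time on the generalized kernel, and its conserved energy is coercive on the symplectic complement. The flow preserves the symplectic form, so the same bound holds in $H^{-1}$, and then in $L^2$ by interpolation. Hence the propagator $U_k$ of $\ii\pt+\Delta+\cV_k$ satisfies
\begin{equation}\label{eq:Wein}
\|U_k(t,t')\|_{L^2\to L^2}\lesssim1+|t-t'| .
\end{equation}

The next lemma is a soft version of the estimates known for charge transfer models~\cite{RSS}. It needs no further spectral information.

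\begin{lemma}\label{LE:1}
Let $U$ be the propagator of $\cL$. For any $\epsilon>0$, one has $\|U(t,t')\|_{L^2\to L^2}\lesssim\ee^{\epsilon|t-t'|}$ for $t,t'$ large enough.
\end{lemma}
\begin{proof}
Fix $\tau\ge1$. Let $J\subset[t_0,\infty)$ have length $\tau$, let $t'\in J$ and $\|f\|=1$. Set $z_0(t)=\ee^{\ii(t-t')\Delta}f$, $z_k(t)=U_k(t,t')f$ and $\tilde z=z_0+\sum_k(z_k-z_0)$. Then
\[
\cL\tilde z=\sum_{j\ne k}\cV_j(z_k-z_0),\qquad
(z_k-z_0)(t)=\ii\int_{t'}^t\ee^{\ii(t-s)\Delta}\cV_kz_k\ud s .
\]
By~\eqref{eq:Kato} and Minkowski's inequality, $\cV_jP_{>M}(z_k-z_0)$ has norm at most $C_\tau M^{-1/2}$ in $L^1(J;L^2)$. For fixed $M$, the kernel of $P_{\le M}\ee^{\ii(t-s)\Delta}$ stays in a bounded set of Schwartz functions, while $|X_j(t)-X_k(s)|\to\infty$ as $t_0\to\infty$. Therefore $\cL\tilde z\to0$ in $L^1(J;L^2)$ as $t_0\to\infty$, uniformly in $f$ and $J$.

By Gronwall's lemma and~\eqref{eq:Wein}, for $t_0$ large we get $\|U(t,t')f\|\le C_0\tau$ on $J$, with $C_0$ independent of $\tau$. We choose $\tau$ with $C_0\tau\le\ee^{\epsilon\tau}$ and iterate.
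\end{proof}

\subsection{Contact points}\label{S:2.3}
Let $h^{(1)}(y)\le h^{(2)}(y)$ be the two smallest of the numbers $h_k(y)$, and set
\[
\sigma=\min_{\R^d}h^{(2)},\qquad \cC=\{y:\ h^{(2)}(y)=\sigma\}.
\]
The points of $\cC$ are called contact points. Along the rays $x=yt$ with $y\in\cC$, two tails meet with the largest possible size, roughly $\ee^{-\sigma t}$.

\begin{lemma}\label{LE:2}
The set $\cC$ is finite and $\sigma>0$. There is $\delta\in(0,1)$ with the following properties. Each $y\in\cC$ lies in an open segment $(v_j,v_k)$, with $h_j(y)=h_k(y)=\sigma$ and $h_l(y)>(1+\delta)\sigma$ for $l\ne j,k$. For $t\ge1$,
\begin{equation}\label{eq:source}
\Big\|F(R)-\sum_kF(R_k)\Big\|\lesssim\ee^{-(1+\delta)\sigma t},\qquad
\|DF(R)-\cV\|_{L^\infty}\lesssim\ee^{-p_*\sigma t}.
\end{equation}
\end{lemma}
\begin{proof}
We have $h^{(2)}=\min_{j\ne k}\max(h_j,h_k)$. The function $\max(h_j,h_k)$ has a unique minimum point. It lies in $(v_j,v_k)$, and $h_j=h_k>0$ there. If three of the $h_k(y)$ were at most $\sigma$, then $y$ would lie in the three open segments joining three distinct points, which is impossible. This proves the first claims.

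By~\eqref{eq:Rk}, $|F(R)-\sum F(R_k)|\lesssim\ee^{-tH(x/t)}$ with $H=(p-1)h^{(1)}+h^{(2)}$. The function $H$ is continuous, grows linearly and is larger than $\sigma$ everywhere. This gives the first bound for $\delta$ small. The second one follows from~\eqref{eq:DF} and $h^{(2)}\ge\sigma$.
\end{proof}

A Galilean transform only changes the constant $c$ in~\eqref{eq:main}. After relabeling and rotating, we may thus assume that
\[
0\in\cC,\qquad v_1=-\frac\sigma{\kappa_1}e_1,\qquad v_2=\frac\sigma{\kappa_2}e_1 .
\]
We fix a unit vector $\bn$ with $\bn\cdot e_1>0$. If $d\ge2$, we choose it so that the line $\R\bn$ contains no other contact point.

Set $\eta=\min(\delta,p_*)/(2p)$. We fix $r_0>0$ so small that the closed balls $B(y,2r_0)$, $y\in\cC$, are disjoint and satisfy the following conditions.
\begin{itemize}
\item On $B(y,2r_0)$, one has $h^{(1)}\ge(1-\eta)\sigma$, and $h_l\ge(1+\delta)\sigma$ for all $l$ outside the pair attached to $y$.
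\item On $B(0,2r_0)$, one has $\bn\cdot\nabla(h_1-h_2)>0$.
\item If $d\ge2$ and $y\ne0$, then $B(y,2r_0)$ does not meet $\R\bn$.
\end{itemize}
There is $\delta_1\in(0,\delta/4]$ such that $h^{(2)}\ge(1+3\delta_1)\sigma$ outside the balls $B(y,r_0)$. Hence there is a smooth partition of unity
\[
1=\sum_{y\in\cC}\chi_y+\sum_{k=1}^K\zeta_k+\zeta_0
\]
with the following properties.
\begin{itemize}
\item $\chi_y=1$ on $B(y,r_0)$, and $\chi_y$ is supported in $B(y,2r_0)$.
\item For $k\ge1$, on the support of $\zeta_k$, one has $h_k\le(1+2\delta_1)\sigma$ and $h_j\ge(1+3\delta_1)\sigma$ for $j\ne k$.
\item On the support of $\zeta_0$, one has $h^{(1)}\ge(1+\delta_1)\sigma$.
\end{itemize}
These functions are always evaluated at $x/t$.

\section{Inelasticity}

\subsection{Outline of the proof of Theorem~\ref{TH:1}}\label{S:3.1}
Let $u$ satisfy~\eqref{eq:conv} and set $w=u-R$. We compare two estimates of the mass located beyond a large distance $X$, at a time of order $\log X$.

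The first is a lower bound by a power of $X$ (Proposition~\ref{PR:3}). At a large time $T$, the tails of $R_1$ and $R_2$ meet with size about $a=\ee^{-\sigma T}$, whereas $w$ has size $a^{1+\delta}$ (Proposition~\ref{PR:2}). Since $\omega_1\ne\omega_2$, the two tails cancel each other again and again (Lemma~\ref{LE:5}). Near such a zero, $F(u)$ is close to $a^p$ times a function which is not smooth.

To detect this singularity, we integrate the equation against a beam whose frequency $N$ is a small power of $1/a$ (Lemma~\ref{LE:4}). The zero contributes $a^p$ times a fixed power of $1/N$ (Lemma~\ref{LE:6}). The cores of the solitary waves contribute much less, because $w$ is smooth up to an error of size about $a^p$ (Lemma~\ref{LE:3}). So the beam has to find some mass at its far ends.

The second estimate bounds the same mass from above by the radiation at $t=-\infty$ (Proposition~\ref{PR:4}). It rests on the approximate convexity in time of the first moment of $|u|^2$ on a moving half-space (Lemma~\ref{LE:8}).

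\subsection{Rate of convergence}

\begin{proposition}\label{PR:2}
For $t$ large, $\|w\|_{\cS([t,t+1])}\lesssim\ee^{-(1+\delta)\sigma t}$.
\end{proposition}
\begin{proof}
We have $\cL w=-h$, where
\begin{equation}\label{eq:h}
h=F(R+w)-\sum_kF(R_k)-\cV w .
\end{equation}
By~\eqref{eq:DF} and~\eqref{eq:source}, for any $\theta\in(0,1]$,
\[
|h|\lesssim\Big|F(R)-\sum_kF(R_k)\Big|+(\ee^{-p_*\sigma t}+\theta)|w|+\theta^{-p}|w|^p .
\]
Suppose that $\|w\|_{\cS([t,t+1])}\lesssim\ee^{-\mu t}$ for some $\mu\ge c_0$. This is true for $\mu=c_0$ by~\eqref{eq:conv}. Taking $\theta=\ee^{-(p-1)c_0t/(2p)}$, we find $c_1>0$, independent of $\mu$, such that
\[
\|h\|_{\cN([t,t+1])}\lesssim\ee^{-\mu't},\qquad \mu'=\min((1+\delta)\sigma,\mu+c_1).
\]
We apply Lemma~\ref{LE:1} with $\epsilon<\min(c_0,\sigma)$. Then $U(t,t+j)w(t+j)\to0$ as $j\to\infty$. Using~\eqref{eq:Str} on each unit interval, we get
\[
\|w(t)\|\lesssim\sum_{j\ge0}\ee^{\epsilon j}\ee^{-\mu'(t+j)}\lesssim\ee^{-\mu't}.
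\]
By~\eqref{eq:Str}, the same bound holds in $\cS([t,t+1])$. Finitely many iterations give the result.
\end{proof}

\subsection{High frequencies of the remainder}\label{S:3.3}
In \S\S\ref{S:3.3}--\ref{S:3.6}, $\varepsilon\in(0,\frac\delta{8d}]$ is a small constant, fixed at the end of the proof of Proposition~\ref{PR:3}. For $T$ large, we set
\[
a=\ee^{-\sigma T},\qquad M=a^{-\varepsilon},\qquad w_\flat=P_{\le M^2}w,\qquad w_\sharp=w-w_\flat .
\]
Implicit constants may depend on $\varepsilon$, but not on $T$.

\begin{lemma}\label{LE:3}
For $|t-T|\le1$, $1\le k\le K$ and any $i\ge0$,
\begin{gather*}
\|w_\flat\|_{L^\infty}\lesssim M^da^{1+\delta},\qquad
\|\zeta_kF(R+w_\flat)\|_{H^i}+\|\cV w_\flat\|_{H^i}\lesssim M^{2i},\\
\|w_\sharp\|\lesssim Ma^{p(1-\eta)} .
\end{gather*}
\end{lemma}
\begin{proof}
Let $t\in I=[T-1,pT]$, $M\le M'\le M^2$ and $w'=P_{\le M'}w$. By Bernstein's inequality and Proposition~\ref{PR:2},
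\[
|\partial_x^\alpha w'|\lesssim(M')^{|\alpha|}M^d\ee^{-(1+\delta)\sigma t}.
\]
Recall that $2\delta_1\le\delta/2$ and $\varepsilon d\le\delta/8$. On the support of $\zeta_k$, \eqref{eq:Rk} then gives $R+w'=R_k(1+\rho)$ with $|\partial_x^\alpha\rho|\le o(1)(M')^{|\alpha|}$. Since $F$ is multiplicative and smooth near $1$,
\begin{equation}\label{eq:smooth}
\|\zeta_kF(R+w')\|_{H^i}\lesssim(M')^i .
\end{equation}
This proves the first line of the lemma.

Now fix an integer $n\ge2p/\varepsilon$. For $0\le j\le n$, set
\[
M_j=M^{1+j/n},\qquad Y_j=\sup_{t\in I}\|P_{>M_j}w(t)\| .
\]
With $w'=P_{\le M_j}w$, we write $-(\ii\pt+\Delta)w=S_1+S_2$, where
\begin{align*}
S_1&=\sum_{k=1}^K\big(\zeta_kF(R+w')-F(R_k)\big),\\
S_2&=F(R+w)-F(R+w')+\Big(1-\sum_{k=1}^K\zeta_k\Big)F(R+w').
\end{align*}
By~\eqref{eq:smooth}, $\|P_{>M_{j+1}}S_1\|\lesssim M^{-i/n}$ for any $i$, and this is at most $a^p$ for $i$ large. Next,
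\[
|S_2|\lesssim\sum_k|R_k|^{p-1}|P_{>M_j}w|+\Big(1-\sum_{k=1}^K\zeta_k\Big)|R|^p+|w|^p+|w'|^p .
\]
We split $S_2$ into pieces bounded by each of these terms, and we apply $P_{>M_{j+1}}$ to the Duhamel formula from the time $pT$, at which $\|w\|\lesssim a^p$.

By the dual of~\eqref{eq:Kato}, the first terms contribute at most $CM^{-1/2}T^{1/2}Y_j$. The next term has $L^2$ norm at most $CT^{d/2}a^{p(1-\eta)}$, because $h^{(1)}\ge(1-\eta)\sigma$ on its support. The last two terms have norm at most $Ca^p$ in $\cN$ on each unit interval, by Proposition~\ref{PR:2}. Hence
\[
Y_{j+1}\lesssim T^{d+1}\big(M^{-\frac12}Y_j+a^{p(1-\eta)}\big).
\]
Since $Y_0\lesssim1$ and $M^{-n/2}\le a^p$, we obtain $Y_n\lesssim T^{n(d+1)}a^{p(1-\eta)}$. Any power of $T$ is $O(M)$, so the proof is complete.
\end{proof}

\subsection{Beams}
Let $x_*$ be a point in a fixed bounded set, let $N\in[M^3,2M^3]$ and $\gamma\in\R$. We fix $s_0\in(0,\frac12]$ below. We use the variables
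\[
s=t-T,\quad \varrho=\bn\cdot(x-x_*),\quad x_\perp=x-x_*-\varrho\,\bn,\quad \vartheta=N\varrho-N^2s,
\]
and we set
\[
G_0=\ee^{\ii\gamma}\chi(s/s_0)\chi(|x_\perp|),\qquad
\cT=\big\{|s|\le s_0,\ |x_\perp|\le1,\ |\varrho|\le2\sqrt N\big\}.
\]

\begin{lemma}\label{LE:4}
For any $n\ge1$, there is a function $g=\ee^{\ii\vartheta}G^++\ee^{-\ii\vartheta}G^-$ with the following properties. The functions $G^\pm$ are supported in $\cT$, and they are bounded with all their derivatives, uniformly in $T$, $N$ and $\gamma$. Moreover,
\begin{gather}
|\partial^\alpha(G^+-G_0)|+|\partial^\alpha G^-|\lesssim\frac{1+|\varrho|}N\quad\text{for }|\varrho|\le\sqrt N,\label{eq:G}\\
|\cL g|\lesssim N^{-n}+\sqrt N\,\mathbf 1_{|\varrho|\ge\sqrt N}.\label{eq:Lg}
\end{gather}
\end{lemma}
\begin{proof}
This is a WKB construction. With $\cL_1=\ii\pt+\Delta+V_1$, we compute
\begin{align*}
\cL g&=\ee^{\ii\vartheta}\big(2\ii N\partial_\varrho G^++\cL_1G^++V_2\overline{G^-}\big)\\
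&\quad+\ee^{-\ii\vartheta}\big(-2N^2G^--2\ii N\partial_\varrho G^-+\cL_1G^-+V_2\overline{G^+}\big).
\end{align*}
Set $G_0^+=G_0$ and $G_0^-=G_1^-=0$. For $j\ge0$, define
\begin{align*}
2\ii\partial_\varrho G^+_{j+1}&=-\cL_1G_j^+-V_2\overline{G_j^-},\qquad G_{j+1}^+|_{\varrho=0}=0,\\
2G^-_{j+2}&=-2\ii\partial_\varrho G^-_{j+1}+\cL_1G_j^-+V_2\overline{G_j^+}.
\end{align*}
These functions are supported in $\{|s|\le s_0,\ |x_\perp|\le1\}$, and by induction $|\partial^\alpha G_j^\pm|\lesssim(1+|\varrho|)^j$. For $|\varrho|\le2\sqrt N$, the sums $\sum_{j\le J}N^{-j}G_j^\pm$ thus leave an error $O(N^{1-J/2})$. We take $J=2n+2$ and multiply these sums by $\chi(\varrho/(2\sqrt N))$.
\end{proof}

Since $N\ge M^3$, integrating by parts in $\varrho$ gives the following principle:
\begin{equation}\label{eq:IBP}
\text{if }|\partial_x^\alpha H|\lesssim M^{2|\alpha|+2d}\text{ on }\cT\text{ for all }\alpha,\text{ then }\iint H\bar g=O(N^{-i})\text{ for all }i.
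\end{equation}
Such terms are negligible, because $a$ is comparable to a fixed power of $1/N$.

\subsection{Zeros of the tails}
Write $-R_2/R_1=\ee^{\Lambda+\ii\theta}$, where $\Lambda=\log|R_2/R_1|$ and $\theta=\beta x_1+\Omega t+\theta_0$. By~\eqref{def:R}, $\beta=\frac12(|v_1|+|v_2|)>0$ and
\[
\Omega=\omega_2-\omega_1-\frac{|v_2|^2-|v_1|^2}4=(\omega_2-\omega_1)\Big(1+\frac{\sigma^2}{4\omega_1\omega_2}\Big)\ne0 .
\]
We fix $s_0=\min(\frac12,\pi/|\Omega|)$.

\begin{lemma}\label{LE:5}
There are an unbounded set of times $\TT\subset(0,\infty)$ with bounded gaps, and bounded points $x_*=x_*(T)$ for $T\in\TT$, such that the following holds. One has $\Lambda(T,x_*)=0$ and $\theta(T,x_*)\in2\pi\mathbb Z$. As $T\to\infty$, in $C^\infty_{\rm loc}$,
\[
Z(s,x):=(\Lambda+\ii\theta)(T+s,x_*+x)-\ii\theta(T,x_*)\ \longrightarrow\ (\kappa_1+\kappa_2+\ii\beta)x_1+\ii\Omega s .
\]
If $d\ge2$, then on any bounded set the zeros of $Z$ form a graph $(s,x_1)=(s^\circ(x'),x_1^\circ(x'))$ through the origin. In $C^\infty_{\rm loc}$, one has $x_1^\circ\to0$ and $Ts^\circ\to\frac12\nu_0|x'|^2$ for some $\nu_0\ne0$.
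\end{lemma}
\begin{proof}
For bounded $x$, we have
\[
|x-X_1(t)|=\frac{\sigma t}{\kappa_1}+(x-b_1)\cdot e_1+o(1),\quad
|x-X_2(t)|=\frac{\sigma t}{\kappa_2}-(x-b_2)\cdot e_1+o(1).
\]
Moreover,
\[
\nabla\log|R_k|=-\kappa_k\lambda(\kappa_k|x-X_k|)\frac{x-X_k}{|x-X_k|},\qquad
\pt\log|R_k|=-v_k\cdot\nabla\log|R_k| .
\]
The asymptotics of $\phi$ and $\lambda$ therefore give, as $T\to\infty$, in $C^\infty_{\rm loc}$ in the variables $(s,x)$,
\begin{align*}
\Lambda(T+s,x)&\to(\kappa_1+\kappa_2)x_1+\text{const},\\
T\nabla_{x'}\Lambda(T+s,x)&\to\sigma^{-1}\big(\omega_1(x'-b_1')-\omega_2(x'-b_2')\big).
\end{align*}
The right sides define an invertible affine map of $x$, since $\omega_1\ne\omega_2$. By the implicit function theorem, there is a bounded continuous curve $x_*(t)$, for $t$ large, on which $\Lambda=0$ and $\nabla_{x'}\Lambda=0$. On this curve, $\theta=\Omega t+O(1)$. We let $\TT$ be the set of times at which it belongs to $2\pi\mathbb Z$. The limit of $Z$ follows, and we also have $T\nabla_{x'}Z\to\sigma^{-1}(\omega_1-\omega_2)x'$.

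The limit of $Z$ is an invertible real-linear function of $(s,x_1)$. This gives the graph. Differentiating $Z(s^\circ,x_1^\circ,x')=0$, we find
\[
\partial_sZ\;T\nabla s^\circ+\partial_{x_1}Z\;T\nabla x_1^\circ=-T\nabla_{x'}Z .
\]
Passing to the limit in the real and imaginary parts, we get $T\nabla s^\circ\to\nu_0x'$ with
\[
\nu_0=\frac{\beta(\omega_1-\omega_2)}{\sigma\Omega(\kappa_1+\kappa_2)}.\qedhere
\]
\end{proof}

From now on $T\in\TT$, and the beam $g$ is centered at $x_*(T)$. For $y\in\cC$ with attached pair $(j,k)$, set
\[
I_y=\iint\chi_y\,F(R_j+R_k)\,\bar g\ud x\ud t .
\]

\begin{lemma}\label{LE:6}
For $T\in\TT$ large, one can choose $N\in[M^3,2M^3]$ and $\gamma\in\R$ so that
\[
\Re\sum_{y\in\cC}I_y\ge a^pN^{-2p-4-d}.
\]
\end{lemma}
\begin{proof}
\emph{Localization of $I_0$.} We translate $x$ by $x_*$. For $x/t\in B(0,2r_0)$, we have $\nabla\Lambda=\nabla(h_1-h_2)(x/t)+o(1)$, so $\partial_\varrho\Lambda\gtrsim1$. On the support of $\chi_0g$, it follows that $|\Lambda|\ge1$ for $|\varrho|\ge C$. For $|\varrho|\le C$, we use Lemma~\ref{LE:5} and $s_0|\Omega|\le\pi$. We find that
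\[
|R_1+R_2|\gtrsim|R_1|+|R_2|
\]
on this support, outside any fixed neighborhood of $\{s=x_1=0\}$. Where this inequality holds, $F(R_1+R_2)$ has bounded derivatives. By~\eqref{eq:IBP}, we may insert in $I_0$ a cutoff to a small fixed neighborhood of $\{s=x_1=0\}$. The variable $x'$ is then bounded, since $\bn\cdot e_1\ne0$.

\emph{Evaluation of $I_0$.} In this neighborhood, $R_1+R_2=R_1Z\,(1-\ee^Z)/Z$. Thus
\[
F(R_1+R_2)=F(R_1(T,x_*))\,F(Z)\,H,
\]
where $H$ has bounded derivatives and equals $-1$ at the origin. Consider first the term $\ee^{-\ii\vartheta}\overline{G^+}$ of $\bar g$. For fixed $x'$, the phase $-\vartheta$ is affine in $(s,x_1)$, with gradient $N^2(1,O(1/N))$. By Lemma~\ref{LE:A} of the appendix and~\eqref{eq:G}, the integral in $(s,x_1)$ equals
\[
F(R_1(T,x_*))\,N^{-2p-4}\,\ee^{\ii N^2\Phi(x')/T}\big(\ee^{-\ii\gamma}\Gamma(x')+O(1/N)\big),
\]
where
\[
\Phi=Ts^\circ-\frac TN\,\bn\cdot(x_1^\circ,x').
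\]
Here $\Gamma$ does not depend on $N$ or $\gamma$, it has bounded derivatives, and $|\Gamma(0)|\gtrsim1$. The error term can be differentiated in $x'$, and both terms have bounded support.

If $d\ge2$, then $\Phi\to\frac12\nu_0|x'|^2$ in $C^\infty_{\rm loc}$, and we apply the stationary phase theorem~\cite[Theorem~7.7.5]{Ho} with the large parameter $N^2/T$. The term of $\bar g$ containing $G^-$ is treated in the same way and is smaller by a factor $1/N$. In all dimensions, we obtain
\begin{equation}\label{eq:I0}
I_0=|R_1(T,x_*)|^p\,N^{-2p-4}\big(T/N^2\big)^{\frac{d-1}2}\big(\ee^{-\ii\gamma}\Gamma_0+o(1)\big),\qquad|\Gamma_0|\gtrsim1 .
\end{equation}
We choose $\gamma$ so that $\ee^{-\ii\gamma}\Gamma_0>0$. Note that $|R_1(T,x_*)|\gtrsim T^{-(d-1)/2}a$ by~\eqref{eq:Rk}. If $d\ge2$, then $I_y=0$ for $y\ne0$ by the choice of $\bn$ and $r_0$, and any $N$ is suitable.

\emph{The other contact points when $d=1$.} In this case $\Gamma_0$ and $\gamma$ do not depend on $N$. Let $y\ne0$ be a contact point with pair $(j,k)$. In the Galilean frame of velocity $y$, the computation of Lemma~\ref{LE:5} applies to this pair, since $\omega_j\ne\omega_k$. Hence $R_j+R_k$ has a bounded number of zeros $(s_l,\varrho_l)$ with $|s_l|\le1$ in the support of $\chi_y$, and they are uniformly nondegenerate. At these points, $\varrho_l=yT+O(1)$ and $|R_j|\lesssim a$. The two previous steps give
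\[
I_y=a^pN^{-2p-4}\Big(\sum_l\Gamma_l\,\ee^{\ii(N^2s_l-N\varrho_l)}+o(1)\Big),
\]
where the numbers $\Gamma_l$ are bounded and independent of $N$.

The derivative in $N$ of the phase is $2Ns_l-\varrho_l$. If it has modulus less than $1$ somewhere in $[M^3,2M^3]$, then $|s_l|\gtrsim T/M^3$, and this happens only on an interval of length $O(M^3/T)$. Elsewhere we apply van der Corput's lemma. So each exponential has mean value $o(1)$ on $[M^3,2M^3]$. For some $N$ in this interval, we thus have $\Re\sum_{y\ne0}I_y\ge-o(1)a^pN^{-2p-4}$. We conclude with~\eqref{eq:I0}.
\end{proof}

\subsection{Algebraic tail}\label{S:3.6}

\begin{proposition}\label{PR:3}
There is $m_0>0$ such that, for every large $X$, there is $t\in[0,m_0\log X]$ with
\[
\int_t^{t+1}\int_{|x|>X}|u|^2\ge X^{-m_0}.
\]
\end{proposition}
\begin{proof}
Let $T\in\TT$ be large and let $g$ be given by Lemmas~\ref{LE:4} and~\ref{LE:6}. In this proof, the exponents $C$ and $c>0$ do not depend on $\varepsilon$. Set $\cT'=\cT\cap\{|\varrho|\ge\sqrt N\}$. The measure of $\cT$ is $O(\sqrt N)$. Since $\cL w=-h$ and $\cL$ is symmetric, \eqref{eq:Lg} gives
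\begin{equation}\label{eq:test}
\Big|\int\langle h,g\rangle\ud t\Big|=\Big|\int\langle w,\cL g\rangle\ud t\Big|\lesssim N^{1-n}+N\|w\|_{L^2(\cT')} .
\end{equation}
We decompose the function $h$ of~\eqref{eq:h} as
\begin{align*}
h&=\Big[\sum_{k=1}^K\big(\zeta_kF(R+w_\flat)-F(R_k)\big)-\cV w_\flat\Big]
+E+\Big(\zeta_0+\sum_{y\in\cC}\chi_y\Big)F(R+w_\flat),\\
E&=F(R+w)-F(R+w_\flat)-\cV w_\sharp .
\end{align*}
The bracket is negligible, by Lemma~\ref{LE:3} and~\eqref{eq:IBP}.

Since $|w_\flat|\lesssim a$, \eqref{eq:DF} and~\eqref{eq:source} give
\[
|E|\lesssim a^{p_*}|w_\sharp|+|w_\sharp|^{1+p_*}+|w_\sharp|^p .
\]
We use Lemma~\ref{LE:3} for the first two terms, and the $L^{p+1}$ bound of Proposition~\ref{PR:2} for the last one. By H\"older's inequality and $\eta\le p_*/(2p)$,
\[
\|E\|_{L^1(\cT)}\lesssim N^C\big(a^{p_*+p(1-\eta)}+a^{p(1-\eta)(1+p_*)}+a^{p(1+\delta)}\big)\lesssim N^Ca^{p+c}.
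\]

On the support of $\zeta_0$, we have $|F(R+w_\flat)|\lesssim a^{p(1+\delta_1)}$. On the support of $\chi_y$, with attached pair $(j,k)$, all the $R_l$ are $O(a^{1-\eta})$ and those with $l\ne j,k$ are $O(a^{1+\delta})$. Hence
\[
|F(R+w_\flat)-F(R_j+R_k)|\lesssim a^{(p-1)(1-\eta)}M^da^{1+\delta}\le M^da^{p+\delta/2}.
\]

Inserting these bounds in~\eqref{eq:test} and using Lemma~\ref{LE:6}, we obtain
\[
a^pN^{-2p-4-d}\lesssim N^Ca^{p+c}+N^{1-n}+N\|w\|_{L^2(\cT')} .
\]
Recall that $N\le2a^{-3\varepsilon}$. We fix $\varepsilon$ so small that the first term on the right is absorbed by the left side. Then we fix $n$ so large that the second term is absorbed. On $\cT'$, the function $R$ is smaller than any power of $1/N$. Thus $\|u\|_{L^2(\cT')}\ge N^{-m}$ for some fixed $m$.

Given $X$ large, the gaps of $\TT$ being bounded, we can choose $T\in\TT$ with $2X\le M^{3/2}\lesssim X$. Then $\cT'\subset[T-\frac12,T+\frac12]\times\{|x|>X\}$, $N\lesssim X^2$ and $T\lesssim\log X$. The result follows.
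\end{proof}

\subsection{Virial estimate}\label{S:3.7}
Let $V_0=1+\max_k|v_k|$.

\begin{lemma}\label{LE:7}
There is $c>0$ such that $\|(|x|-V_0t)_+u(t)\|\lesssim\ee^{-ct}$ for $t\ge0$. Moreover, $\|xu(t)\|\lesssim1+|t|$ for all $t\in\R$.
\end{lemma}
\begin{proof}
By~\eqref{eq:conv}, $\|u(t)\|_{H^1(|x|>V_0t)}\lesssim\ee^{-ct}$ for $t\ge0$. Let $\psi=\min((|x|-V_0t)_+,L)$. The local conservation of mass gives
\[
\Big|\frac{\textnormal d}{\textnormal dt}\|\psi u\|^2\Big|\lesssim\ee^{-ct}\|\psi u\|,
\]
uniformly in $L$, and $\|\psi u(t)\|\to0$ as $t\to+\infty$. We integrate from $+\infty$ and let $L\to\infty$. The second bound follows from $|\frac{\textnormal d}{\textnormal dt}\|xu\||\le2\|\nabla u\|$.
\end{proof}

We define a measure $\fm_t$ on $\R$ and an exponent $\nu$ by
\[
\int\psi\ud\fm_t=\int_t^{t+1}\int_{\R^d}\psi(x_1)|u(t',x)|^2\ud x\ud t',\qquad\nu=\frac{p_*}{16}.
\]
In the virial identity, the nonlinear term has the wrong sign. It cannot be absorbed directly, since small solitary waves may travel along the boundary of the half-space. In the next proof, a maximization moves this boundary to a place where the density is low.

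\begin{lemma}\label{LE:8}
For any $m>0$, there is $C>0$ such that the following holds for $\Theta\ge C$. Let $J$ be an interval of length at most $\Theta$, let $Y$ be an affine function with $|Y'|\le\Theta^{1/4}$, and let $\Theta^{-m}\le\mu\le1+\|u\|^2$. Assume that
\[
\fm_t\big([Y(t)-4\Theta^{1-\nu},\infty)\big)\le\mu\quad\text{for all }t\in J .
\]
Then $f(t)=\int(r-Y(t))_+\ud\fm_t(r)$ differs from a convex function on $J$ by at most $C\mu\Theta^{1-\nu}$.
\end{lemma}
\begin{proof}
Set $A=\Theta^{1/2}$ and $D=\Theta^{1-\nu}$. Note that $\ee^{-D/A}$ is smaller than any power of $1/\Theta$. Let $\psi(z)=\log(1+\ee^z)$. Then $\psi''$ is comparable to $\ee^{-|z|}$, and $|\psi''''|+|\psi-z_+|\lesssim\ee^{-|z|}$. Define
\begin{align*}
W(t,\rho)&=A\int\psi\Big(\frac{r-Y(t)-\rho}A\Big)\ud\fm_t(r),\\
f^*(t)&=\max_{|\rho|\le3D}\Big(W(t,\rho)-\frac{2\mu\rho^2}D\Big).
\end{align*}
The assumption gives $|\partial_\rho W|\le2\mu$ for $|\rho|\le3D$, and $|W(t,0)-f(t)|\lesssim\mu A$. So any maximizer satisfies $|\rho|\le D$, and $|f^*-f|\lesssim\mu D$.

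We claim that at any time $t\in J$ and any corresponding maximizer $\rho$,
\begin{equation}\label{eq:claim}
\pt^2W(t,\rho)\ge-C\mu\Theta^{-1-\nu}.
\end{equation}
This implies the lemma. Indeed, fix $t_1\in J$. The continuous function $f^*+C\mu\Theta^{-1-\nu}(t-t_1)^2$ is then touched from below, at every point, by a $C^2$ function with positive second derivative at that point. Hence it is convex.

To prove~\eqref{eq:claim}, let $r_*=Y(t)+\rho$. For $A\le\ell\le2D$, maximality gives
\[
W(t,\rho+\ell)+W(t,\rho-\ell)-2W(t,\rho)\le4\mu\ell^2/D .
\]
By the convexity of $\psi$, the left side is at least $c\,\ell\,\fm_t([r_*-\frac\ell2,r_*+\frac\ell2])$. For $j\in\mathbb Z$, set
\begin{gather*}
\Sigma_j=[t,t+1]\times\{|x_1-r_*-jA|\le A\},\\
\mu_j=\iint_{\Sigma_j}|u|^2,\qquad k_j=\iint_{\Sigma_j}|2\partial_{x_1}u-\ii Y'u|^2 .
\end{gather*}
Taking $\ell=2(1+|j|)A$, we have proved that
\begin{equation}\label{eq:muj}
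\mu_j\lesssim\mu(1+|j|)A/D\quad\text{if }1+|j|\le D/A .
\end{equation}
For the other $j$, we only use $\mu_j\lesssim1$.

Let $\tilde\chi_j=\chi((x_1-r_*-jA)/A)$. Then
\[
(\ii\pt+\Delta+|u|^{p-1})(\tilde\chi_ju)=2\tilde\chi_j'\partial_{x_1}u+\tilde\chi_j''u .
\]
We apply~\eqref{eq:Str} on $[t,t+1]$. Using the $H^1$ bound on $u$ and $|Y'|^2\le A$, we get
\begin{align*}
\iint|\tilde\chi_ju|^{p+1}&\lesssim\Big(\mu_j+A^{-2}\iint_{\Sigma_j}|\partial_{x_1}u|^2\Big)^{\frac{p+1}2}\\
&\lesssim\mu_j^{\frac{p+1}2}+A^{-2}k_j+A^{-1}\mu_j .
\end{align*}
With $\psi$ and its derivatives evaluated at $(x_1-r_*)/A$, the virial identity reads
\[
\pt^2W=\frac1A\int_t^{t+1}\!\!\int\Big[\psi''\Big(|2\partial_{x_1}u-\ii Y'u|^2-\frac{2(p-1)}{p+1}|u|^{p+1}\Big)-\frac{\psi''''}{A^2}|u|^2\Big].
\]
The first term is at least $cA^{-1}\sum_j\ee^{-|j|}k_j$, so it absorbs the terms $A^{-2}k_j$. By~\eqref{eq:muj},
\[
\pt^2W\ge-\frac CA\sum_j\ee^{-|j|}\Big(\mu_j^{\frac{p+1}2}+\frac{\mu_j}A\Big)
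\ge-\frac{C\mu}D\Big(\Big(\frac AD\Big)^{\frac{p-1}2}+\frac1A\Big).
\]
The last factor is $O(\Theta^{-2\nu})$ by the choice of $\nu$. This proves~\eqref{eq:claim}.
\end{proof}

Let $\cM(V)$ denote the left side of~\eqref{eq:main}.

\begin{proposition}\label{PR:4}
For any $m>0$, for $V$ large and $0\le t\le V^4$,
\[
\int_t^{t+1}\int_{|x|>8\sqrt d\,V^5}|u|^2\lesssim\cM(V)^{\frac12}+V^{-m}.
\]
\end{proposition}
\begin{proof}
Set $L=V^4$, and use the backward time $\tau=4L-t$. For $v\ge V$, define
\[
\mathcal E(v)=\sup_{\tau\ge L}\fm_{4L-\tau}([v\tau,\infty)).
\]
We claim that, for $V\le v\le2V-2$,
\begin{equation}\label{eq:rec}
\mathcal E(v+2)\lesssim\cM(V)^{\frac12}+L^{-\nu}\mathcal E(v)+L^{-m}.
\end{equation}
Let $f(\tau)=\int(r-(v+1)\tau)_+\ud\fm_{4L-\tau}(r)$. Since $\mathcal E(v+2)\le\sup_{\tau\ge L}f(\tau)/\tau$, it suffices to bound $f(\tau)/\tau$. We use three facts.

First, if $L\le\tau\le2L$, then $2L\le t\le3L$ and $(v+1)\tau\ge V_0(t+1)$. Thus $f(\tau)\lesssim\ee^{-cL}$ by Lemma~\ref{LE:7}.

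Second, let $t_n\to-\infty$ realize the lower limit $\cM(V)$, and let $\tau_n=4L-t_n$. The function $t\mapsto\int(x_1-b)_+|u(t)|^2$ is Lipschitz, uniformly in $b$. Hence
\[
f(\tau_n)\le C+\int_{|x|>V|t_n|}|x||u(t_n)|^2 .
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{LE:7}, $\limsup f(\tau_n)/\tau_n\lesssim\cM(V)^{1/2}$.

Third, let $\theta\ge L$. On $[\theta,16\theta]$, Lemma~\ref{LE:8} applies with $\Theta=16\theta$, $Y=(v+1)\tau$ and $\mu=\mathcal E(v)+L^{-m}$. So $f$ differs there from a convex function by $O(\mu\theta^{1-\nu})$.

Now let $\tau\ge2L$ and $\tau_n\ge2\tau$. Choose points $L=\theta_0<\dots<\theta_l=\tau_n$, one of which is $\tau$, with consecutive ratios in $[2,4]$. Let $\alpha_i$ be the slope of the chord of $f$ over $[\theta_i,\theta_{i+1}]$. The third fact gives $\alpha_i\le\alpha_{i+1}+C\mu\theta_i^{-\nu}$. Since $f\ge0$, we also have $\alpha_{l-1}\le2f(\tau_n)/\tau_n$. So all the slopes are at most $2f(\tau_n)/\tau_n+C\mu L^{-\nu}$. Letting $n\to\infty$, we obtain
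\[
f(\tau)\le f(L)+C\tau\big(\cM(V)^{\frac12}+\mu L^{-\nu}\big),
\]
which proves~\eqref{eq:rec}.

We start from $\mathcal E(V)\le\|u\|^2$ and apply~\eqref{eq:rec} $\lceil m/\nu\rceil$ times. For $V$ large, this gives $\mathcal E(2V)\lesssim\cM(V)^{1/2}+L^{-m}$. If $0\le t\le L$, then $L\le\tau\le4L$, so $\fm_t([8V^5,\infty))\le\mathcal E(2V)$. The same argument applies in each of the $2d$ coordinate directions.
\end{proof}

\subsection{End of the proof of Theorem~\ref{TH:1}}
For $V$ large, we apply Proposition~\ref{PR:3} with $X=8\sqrt d\,V^5$. The time it provides satisfies $t\le m_0\log X\le V^4$. By Proposition~\ref{PR:4} with $m=5m_0+1$,
\[
V^{-5m_0}\lesssim\cM(V)^{\frac12}+V^{-5m_0-1}.
\]
Hence $\cM(V)\gtrsim V^{-10m_0}$ for $V$ large, and then for all $V\ge1$ because $\cM$ is nonincreasing. This is~\eqref{eq:main}. The last assertion follows by taking $V$ larger than the speeds of the given solitary waves. \qed

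\section{Perturbations of the cubic equation}\label{S:4}

We prove Theorem~\ref{TH:2}. Solutions of~\eqref{NLS2} are global and bounded in $H^1(\R)\subset L^\infty(\R)$. Let $\Pi(\rho)=\frac12\rho-\frac2{q+1}\rho^{(q-1)/2}$ and $\omega_q=\max_{\rho>0}\Pi$. For $0<\omega<\omega_q$, the even positive solitary wave satisfies
\[
(\phi_\omega')^2=\phi_\omega^2\big(\omega-\Pi(\phi_\omega^2)\big).
\]
Thus $\phi_\omega\sim c_\omega\ee^{-\sqrt\omega|x|}$, and its logarithmic derivative has the properties used for~\eqref{eq:Rk} and Lemma~\ref{LE:5}. Denoting by $\Pi^{-1}$ the inverse of the increasing branch of $\Pi$, we find
\[
\|\phi_\omega\|^2=\sqrt\omega\int_0^1(\Pi^{-1})'(\omega y)\frac{\ud y}{\sqrt{1-y}} .
\]
Since $\Pi^{-1}$ is convex, this quantity has a positive derivative in $\omega$. The linearized energy is therefore coercive on the symplectic complement of the generalized kernel~\cite{We86}, and~\eqref{eq:Wein} holds.

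Write the nonlinearity as $F=F_0+F_1$, with $F_0(z)=|z|^2z$ and $F_1(z)=-|z|^{q-1}z$, and let $\cV=\sum_kDF(R_k)$. On bounded sets, $F$ satisfies the same pointwise bounds as the cubic nonlinearity, and the nonlinear term of the virial identity is $O(|u|^4)$. So Lemmas~\ref{LE:1} and~\ref{LE:2}, Proposition~\ref{PR:2} and all of \S\ref{S:3.7} hold with $p=3$.

In the definition of $\eta$ and in \S\S\ref{S:3.3}--\ref{S:3.6}, we take $p=q$ and $p_*=1$. Lemmas~\ref{LE:4} and~\ref{LE:5} are unchanged, and Lemma~\ref{LE:6} is applied to $F_1$. Two proofs need an adjustment.

In Lemma~\ref{LE:3}, we have $\|F_0(R+w')\|_{H^i}\lesssim(M')^i$ without any cutoff. We therefore move $(1-\sum_{k\ge1}\zeta_k)F_0(R+w')$ from $S_2$ to $S_1$. By~\eqref{eq:conv}, $\|w\|_{L^\infty}+\|w'\|_{L^\infty}\lesssim\ee^{-c_0t}$, so that
\[
|S_2|\lesssim\Big(\sum_k|R_k|^2+\ee^{-2c_0T}\Big)|P_{>M_j}w|+\Big(1-\sum_{k=1}^K\zeta_k\Big)|R|^q+|w'|^q .
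\]
For $\varepsilon$ small, $\ee^{-2c_0T}\le M^{-1/2}$. Moreover, $\||w'|^q\|\le\|w'\|_{L^\infty}^{q-1}\|w'\|\lesssim a^q$. The recursion for $Y_j$ is thus the same.

In Proposition~\ref{PR:3}, we now have $|E|\lesssim a|w_\sharp|+|w_\sharp|^2$, which gives $\|E\|_{L^1(\cT)}\lesssim N^Ca^{q+c}$. The term $(\zeta_0+\sum\chi_y)F_0(R+w_\flat)$ is negligible by~\eqref{eq:IBP}. The remaining term contains only $F_1$ and is estimated as before.

Propositions~\ref{PR:3} and~\ref{PR:4} hold for~\eqref{NLS2}, and~\eqref{eq:main} follows. \qed

\appendix
\section{}

The following lemma is the only place where we use that $p$ is not an odd integer.

\begin{lemma}\label{LE:A}
Let $p>1$ be different from an odd integer. Let $Z(\zeta,x')$ and $H(\zeta,x')$ be complex-valued functions of $\zeta\in\R^2$, $|\zeta|\le2r$, and of a parameter $x'$, with bounded derivatives of all orders. Assume that $Z(0,x')=0$, that $|Z(\zeta,x')|\ge c|\zeta|$, and that $H$ is supported in $|\zeta|\le r$. Then, for $|\xi|\ge1$,
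\[
\int F(Z)H\,\ee^{\ii\xi\cdot\zeta}\ud\zeta=|\xi|^{-p-2}\Big(\Gamma\Big(\frac\xi{|\xi|},x'\Big)H(0,x')+O(|\xi|^{-1})\Big).
\]
The function $\Gamma$ is smooth, depends only on $D_\zeta Z(0,x')$, and is bounded away from zero. The error bound also holds for all derivatives in $x'$. The constants depend only on $p$, $c$, $r$ and the bounds on the derivatives.
\end{lemma}
\begin{proof}
On $\mathbb C=\R^2$, we have $F(z)=\frac2{p+1}\partial_{\bar z}|z|^{p+1}$. Away from the origin, the Fourier transform of $|z|^{p+1}$ is
\[
2^{p+3}\pi\,\frac{\boldsymbol\Gamma(\frac{p+3}2)}{\boldsymbol\Gamma(-\frac{p+1}2)}\,|\xi|^{-p-3},
\]
where $\boldsymbol\Gamma$ is Euler's function. The constant is not zero, because $\frac{p+1}2$ is not an integer. So, away from the origin, the Fourier transform of $F$ is smooth, homogeneous of degree $-p-2$, and does not vanish. The same is true for $F\circ B$, where $B=D_\zeta Z(0,x')$ is invertible. Multiplying $F\circ B$ by $\chi(|\zeta|/r)$ changes its transform by a term which decays rapidly at infinity.

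In polar coordinates, $F(Z)H$ is $|\zeta|^p$ times a function which is smooth in $(|\zeta|,\zeta/|\zeta|,x')$ up to $|\zeta|=0$. Hence
\[
F(Z)H=H(0,x')\chi(|\zeta|/r)F(B\zeta)+H_1,\qquad|\partial_\zeta^\alpha\partial_{x'}^\beta H_1|\lesssim|\zeta|^{p+1-|\alpha|}.
\]
We split $H_1$ into dyadic pieces $|\zeta|\sim2^{-j}$. The transform of such a piece is $O(2^{-j(p+3)}(1+2^{-j}|\xi|)^{-i})$ for any $i$. These bounds sum to $O(|\xi|^{-p-3})$, and the same holds for $\partial_{x'}^\beta H_1$.
\end{proof}

\end{document}
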